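\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\title{What a non-amenable group of interval exchanges must contain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Br}{Br}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gb}{\overline{G}}

\begin{document}

\maketitle

\begin{abstract}
For a dense subgroup $\Lambda$ of $\R$ containing $1$, let $\A(\Lambda)$ be the group generated by the 3--cycles of subintervals of $[0,1)$ with endpoints in $\Lambda$. We prove that every non-amenable group of interval exchange transformations has a subgroup that maps onto $\A(\Lambda)$, for some $\Lambda\cong\Z^4$, with a locally finite kernel of finite exponent. Consequently, a group of interval exchanges is amenable if it is residually finite, is finitely presented, is a torsion group, satisfies a law, or omits some finite group as a subquotient.
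\end{abstract}

\section{Introduction}

An interval exchange transformation (IET) is a right-continuous bijection of $[0,1)$ that is a translation on each of finitely many subintervals. These maps form a group $\E$. Two problems have guided the study of its subgroups: Katok's question whether $\E$ contains a non-abelian free group, and the question whether $\E$ is amenable (see {\bf\cite{JMMS}}). For linear groups the two problems coincide, since by the Tits alternative {\bf\cite{Tits}} every non-amenable linear group contains a free group. This paper looks for the corresponding statement in $\E$.

\begin{question}\label{question}
What must a non-amenable subgroup of $\E$ contain?
\end{question}

Earlier work restricts either the generators or the algebraic type of the subgroup. Novak {\bf\cite{Novak}} proved that a disjoint rotation map lies in no non-abelian free group. Dahmani, Fujiwara and Guirardel {\bf\cite{DFG1}} found relations between topologically generic pairs of IETs, and Gou\"ezel {\bf\cite{Gouezel}} found them between almost all pairs. Juschenko, Matte Bon, Monod and de la Salle {\bf\cite{JMMS}} proved amenability when the translation lengths generate a subgroup of $\R/\Z$ of rational rank at most two. Solvable and elementary amenable subgroups are studied in {\bf\cite{DFG2}} and {\bf\cite{GL}}.

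Our answer to Question \ref{question} involves the following groups. Let $\Lambda$ be a dense subgroup of $\R$ containing $1$. Given three disjoint half-open subintervals of $[0,1)$ of equal length and with endpoints in $\Lambda$, consider the IET that permutes them cyclically and fixes all other points. Let $\A(\Lambda)$ be the group generated by these 3--cycles. It is an alternating full group in the sense of Nekrashevych {\bf\cite{Nek}}.

\begin{remark}\label{remark A}
For any $n$, each generator of $\A(\Lambda)$ is a product of 3--cycles of short intervals, each lying in a copy of the alternating group $\mathrm{Alt}(n)$. Hence $\A(\Lambda)$ is perfect, contains every finite group, and has no nontrivial finite quotient. It also has elements of infinite order. Indeed, let $c$ be a generator, and let $r$ be an irrational rotation of one of its three intervals, with discontinuity in $\Lambda$. Then $rcr^{-1}$ is a product of two generators, and $c^{-1}rcr^{-1}$ acts on that interval as $r^{-1}$.
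\end{remark}

\begin{theorem}\label{main}
Let $G$ be a non-amenable subgroup of $\E$. Then there are a subgroup $H\le G$, a group $\Lambda\cong\Z^4$ with $1\in\Lambda\le\R$, and a surjective homomorphism $H\to\A(\Lambda)$ whose kernel is locally finite and has finite exponent.
\end{theorem}

\begin{corollary}\label{corollary}
A subgroup of $\E$ is amenable if it has any one of the following properties:
\begin{itemize}
\item[i)] it is residually finite;
\item[ii)] it is finitely presented;
\item[iii)] it is a torsion group, or it is torsion-free;
\item[iv)] it satisfies a law, or more generally some finite group is not a subquotient of it.
\end{itemize}
\end{corollary}

Free groups are residually finite, so part i) includes a negative answer to Katok's question. The rank $4$ in Theorem \ref{main} is the first that is not covered by {\bf\cite{JMMS}}. We do not decide whether the groups $\A(\Lambda)$ of this rank are themselves amenable, and we claim no converse to the theorem.

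The arguments of {\bf\cite{Novak}}, {\bf\cite{DFG1}} and {\bf\cite{Gouezel}} begin with an element that is close to the identity, and an arbitrary subgroup comes with no such element. We construct one in two steps. First, a spectral estimate shows that any set of measure $c_0/\log(1/\theta)$ is fixed, up to an error $\theta$, by a non-amenable subgroup. Second, iterated commutators merge such a set with the fixed set of a given element. Szemer\'edi's theorem ensures that the result still has a long orbit, so that it does not degenerate in the presence of torsion.

The remainder of the proof turns small supports into exact 3--cycles. The idea of shrinking a support by commutators with conjugates of an element of small support is taken from {\bf\cite{Gouezel}}, where it is credited to ChatGPT. We count discontinuities in place of the Diophantine condition used there. The production of 3--cycles from nearly disjoint supports goes back to Jordan and Bochert, and a version for IETs is Proposition 2.2 of {\bf\cite{Novak}}.

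\section{Proof of Theorem \ref{main}}

\subsection{Notation}

Identify $[0,1)$ with $\T=\R/\Z$, and let $\mu$ be Lebesgue measure. The \emph{support} of a map or a group is the complement of its fixed set. Write $[a,b]=a^{-1}b^{-1}ab$. If $a$ and $b$ are bijections of a set and $I=\supp a\cap\supp b$, then
\begin{equation}\label{support}
\supp[a,b]\subseteq I\cup a^{-1}I\cup b^{-1}I .
\end{equation}
If moreover $aI$ and $bI$ are both disjoint from $I$, then
\begin{equation}\label{cycle}
aba^{-1}b^{-1}\ \text{ is the 3--cycle }\ z\mapsto az\mapsto bz\mapsto z\quad(z\in I),
\end{equation}
and it fixes all other points. Both facts are checked by tracing a point through the commutator.

Let $H\le\E$ be finitely generated. By Imanishi's theorem ({\bf\cite{GLP}}, Theorem 3.1; see Section 2.1 of {\bf\cite{DFG2}}), $\T$ is partitioned into finitely many $H$-invariant sets, each a finite union of intervals. On one of them, possibly empty, $H$ acts through a finite group. In each of the others every orbit is dense, and these are called the \emph{components} of $H$. Since translations commute, there is a $d$ such that the elements of word length at most $n$ use only $O(n^d)$ translation lengths in total. In particular, orbits have uniformly polynomial growth.

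When working in a finitely generated group $G$, choose a countable dense subgroup $\Gamma\le\T$ that contains all translation lengths and discontinuities of elements of $G$, and the endpoints of all components of finitely generated subgroups. Replace each $a\in\Gamma$ by two points $a^-<a^+$. The result is a Cantor set $X$ on which $G$ acts by homeomorphisms. An \emph{interval} of $X$ is a set $[a^+,b^-]$, written $[a,b)$. The components and the fixed set of a finitely generated subgroup are clopen in $X$. The action on each component is minimal; for the points $a^-$ this follows by reversing the orientation.

Let $\Br(g)$ be the set of points of $X$ that lie over discontinuities of $g\colon\T\to\T$. Then $\Br(g^{-1})=g\Br(g)$ and $|\Br(gh)|\le|\Br(g)|+|\Br(h)|$.

The \emph{random walk} on a finitely generated group is $g_n=s_n\cdots s_1$, where the $s_i$ are independent and uniform in a finite symmetric generating set $S$ containing the identity.

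\subsection{Toral components}

Let $H$ be finitely generated. An interval $J$ is \emph{sliding} for $H$ if there is a subgroup $\Lambda\cong\Z^4$ of $\R$ such that, for each $\lambda\in\Lambda$ with $|\lambda|\le|J|$, some element of $H$ acts on $J$ as $x\mapsto x+\lambda$. A component is \emph{toral} if it contains a sliding interval.

Subintervals of sliding intervals are sliding. By minimality, every nonempty open subset of a toral component contains a sliding interval. Toral components remain toral under conjugation, and they lie in toral components of any larger finitely generated group. Taking $\lambda$ small shows that a group with a toral component has elements with arbitrarily long orbits.

We will use the following criterion.
\begin{itemize}
\item[$(\ast)$] If four elements of $H$ translate an interval $I$ by rationally independent amounts $\lambda_i$ with $|\lambda_i|\le|I|/100$, then $I$ contains a sliding interval.
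\end{itemize}
Indeed, any $\lambda\in\langle\lambda_1,\dots,\lambda_4\rangle$ is a sum of terms $\pm\lambda_i$, which can be ordered so that all partial sums have absolute value at most $|\lambda|+\max|\lambda_i|$. So a short interval in the middle of $I$ is sliding.

\begin{lemma}\label{toral}
If $H$ is finitely generated and its restriction to a component $M$ is non-amenable, then $M$ is toral.
\end{lemma}

\begin{proof}
We use two known results. The first is that a finitely generated group of IETs is amenable if the random walk on each of its orbits is recurrent ({\bf\cite{JMMS}}, Lemma 2.2, Theorem 4.2 and Proposition 5.3).

For the second, note that the continuous pieces of the generators form a minimal system of isometries on $M$; see Section 2.1 of {\bf\cite{DFG2}}. Two points are in the same \emph{regular orbit} if they are joined by a word in which each letter is continuous at the point where it is applied. By {\bf\cite{GLP}} and {\bf\cite{Gab}} (see also {\bf\cite{BF}}), one of the following holds:
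\begin{itemize}
\item[(a)] the system is homogeneous: there are an open interval $J_0$ and a finitely generated dense group $P\le\R$ such that two points of $J_0$ are in the same regular orbit exactly when their difference is in $P$;
\item[(b)] every orbit is quasi-isometric to a tree with finitely many ends.
\end{itemize}
In case (b) the orbits are recurrent, so (a) holds.

Partition $M$ into finitely many intervals, and move each into $J_0$ by an element of $H$. This gives a Lipschitz map of bounded multiplicity from each orbit to the part of a coset of $P$ that lies in $J_0$. That set is a slab in $\Z^{\operatorname{rank}P}$, so the orbits are recurrent if $\operatorname{rank}P\le3$. Hence $P$ contains four rationally independent elements $\lambda_i$, which we take smaller than $|J_0|/100$.

Each point in the closed middle half of $J_0$ has a neighborhood that is translated by $\pm\lambda_i$ by a single element of $H$. By compactness, the same is true of every sufficiently short interval in the middle half. The argument for $(\ast)$ now gives a sliding interval.
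\end{proof}

The next lemma is a standard entropy argument for orbits of subexponential growth.

\begin{lemma}\label{equidistribution}
Let $M$ be a toral component of $H$, and let $U$ be clopen. For the random walk on $H$,
\[
\frac1n\sum_{i<n}\mathbb P(g_ix\in U)\longrightarrow\frac{\mu(U\cap M)}{\mu(M)}\qquad\text{uniformly in }x\in M .
\]
\end{lemma}

\begin{proof}
An invariant probability measure on $M$ has no atoms. On a sliding interval it is invariant under a dense set of translations, so it is a multiple of $\mu$ there. By minimality it is a multiple of $\mu$ on $M$.

Let $p_i$ be the law of $g_ix$, so that $p_{i+1}$ is the average of the measures $sp_i$ for $s\in S$. By Pinsker's inequality, the Shannon entropies satisfy
\[
\operatorname{Ent}(p_{i+1})-\operatorname{Ent}(p_i)\ge\frac1{2|S|}\sum_{s\in S}\|sp_i-p_{i+1}\|_1^2 .
\]
Polynomial growth gives $\operatorname{Ent}(p_n)=O(\log n)$, uniformly in $x$. So every weak limit of the measures $\frac1n\sum_{i<n}p_i$ is invariant, even if $x$ varies with $n$.
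\end{proof}

Until Section \ref{end}, assume that \emph{$G$ is finitely generated and non-amenable, and that it acts minimally on $X$}. By Lemma \ref{toral}, $X$ is a toral component of $G$.

\subsection{Fixing a prescribed set}

\begin{proposition}\label{fixing}
There is a constant $c_0>0$ with the following property. If $0<\theta<1/2$ and $Z_0$ is a clopen set with $\mu(Z_0)\le c_0/\log(1/\theta)$, then $G$ has a finitely generated non-amenable subgroup $H$ with $\mu(Z_0\setminus\Fix H)\le\theta$.
\end{proposition}

\begin{proof}
We work on $\T$, and may assume that $\mu(Z_0)>\theta$. By Kesten's theorem {\bf\cite{Kesten}}, the random walk operator has norm $\rho<1$ on $\ell^2(G)$. If $K\le G$ is amenable, then $\ell^2(G/K)$ is weakly contained in $\ell^2(G)$, so
\begin{equation}\label{coset}
\mathbb P(g_n\in gK)\le\rho^n\qquad\text{for all }g\in G .
\end{equation}

For $j\ge1$, let $\Omega_j$ be the space of unions of $j$ disjoint nondegenerate closed arcs. Given $\alpha>0$, equip $\Omega_j$ with $\alpha^{2j}$ times Lebesgue measure on the unordered set of endpoints. Each set of endpoints bounds two elements of $\Omega_j$. The resulting measure $\omega$ on $\bigcup_j\Omega_j$ therefore has total mass $\sum_j2\alpha^{2j}/(2j)!\le2e^\alpha$.

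Let $\Omega'$ be the set of $Z\in\bigcup_j\Omega_j$ whose pointwise stabilizer is amenable. Say that $s\in S$ \emph{cuts} $Z$ if $Z$ contains a discontinuity of $s$. The map $Z\mapsto sZ$ is an $\omega$-preserving bijection from the sets not cut by $s$ to the sets not cut by $s^{-1}$, and it preserves $\Omega'$ and $j$. Hence
\[
Qf(Z)=\frac1{|S|}\sum_{s\text{ does not cut }Z}f(sZ)
\]
is a self-adjoint operator on each space $L^2(\Omega'\cap\Omega_j)$.

The number $Q^n1(Z)$ is the probability that the walk moves $Z$ for $n$ steps without cutting it. In that event $g_n$ translates each arc of $Z$, so there are $O(n^{dj})$ possibilities for $g_n|_Z$. By \eqref{coset}, $Q^n1\le C_jn^{dj}\rho^n$ on $\Omega'\cap\Omega_j$. By Schur's test, $\|Q^n\|$ has the same bound. Since $\|Q\|=\|Q^n\|^{1/n}$, we get $\|Q\|\le\rho$ for every $j$, and therefore
\begin{equation}\label{upper}
\int_{\Omega'}Q^n1\,d\omega\le2e^\alpha\rho^n\qquad\text{for all }n\text{ and }\alpha .
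\end{equation}

Suppose that the conclusion fails. Then $\Omega'$ contains every finite union of disjoint closed arcs $Z\subseteq Z_0$ with $\mu(Z_0\setminus Z)\le\theta$. Put $p=c_0/\log(1/\theta)$, and let $D$ be the set of all discontinuities of elements of $S$. Given a trajectory of the walk, mark the endpoints of $Z_0$ and those points $g_i^{-1}a$, with $a\in D$ and $i<n$, that lie in $Z_0$. The elements $g_i^{-1}$ and $g_i$ have the same law. So by Lemma \ref{equidistribution} and Markov's inequality, for large $n$ there are at most $k=4|D|pn$ marks with probability at least $1/2$.

For such a trajectory put $\delta=\theta/n$. Delete from $Z_0$ the $\delta$-neighborhoods of the marks, and discard the remaining arcs of length less than $3\delta$. At most $k$ arcs are left. Shorten each of them at each end by an arbitrary amount in $(0,\delta)$. The resulting sets $Z$ are not cut by this trajectory, and
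\[
\mu(Z_0\setminus Z)\le7\delta k=28|D|p\,\theta\le\theta
\]
if $c_0$ is small. So they lie in $\Omega'$. If $\alpha\delta\le1$, they form a set of $\omega$-measure at least $(\alpha\delta)^{2k}$.

Take $\alpha=\gamma n$, where $\gamma=\min\{1,\frac12\log(1/\rho)\}$. Averaging over trajectories and using \eqref{upper} gives
\[
\tfrac12(\gamma\theta)^{8|D|pn}\le2e^{-\gamma n}
\]
for all large $n$. This is false if $8|D|p\log(1/\gamma\theta)<\gamma$. For small enough $c_0$, that inequality holds for all $\theta<1/2$.
\end{proof}

\subsection{Construction of elements with small support}

\begin{proposition}\label{small}
For every $N$ and every $\eta>0$, some element of $G$ has an orbit of at least $N$ points and a support of measure less than $\eta$.
\end{proposition}

\begin{proof}
Let $m_N$ be the infimum of $\mu(\supp g)$ over the elements that have an orbit of at least $N$ points. The sequence $m_N$ is nondecreasing. Suppose that its limit $m$ is positive.

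\medskip\noindent\emph{Choice of constants.}
Put $q=\lceil(4/m)\log(4/m)\rceil$, and for $\epsilon>0$ put
\[
\theta=\epsilon^4,\qquad L=\lceil4/\epsilon^2\rceil,\qquad\kappa=\lceil q\log(1/\theta)/c_0\rceil,\qquad\beta=\frac{\epsilon}{144\kappa^2}.
\]
Since $\kappa=O(\log(1/\epsilon))$, we can fix $\epsilon$ so small that
\begin{equation}\label{constants}
\epsilon\le\frac m{4q},\qquad\theta\le\frac\beta2,\qquad(L+2)\theta\le\frac\epsilon{12\kappa},\qquad4\epsilon+4(L+1)\theta<\frac m{8\kappa}.
\end{equation}
Fix $N\ge2$ with $m_N>m-\epsilon$. By Szemer\'edi's theorem {\bf\cite{Sz}}, there is an $N'\ge N$ such that every subset of $\{1,\dots,N'\}$ of density at least $\beta/2$ contains an arithmetic progression of length $N$. Let $\ell$ be a multiple of $4\cdot L!$ with $\ell\ge4(L+N')$ and $\ell\ge L/\theta$.

Call an element \emph{$n$-long} if it has an orbit of more than $n$ points, and its orbits of between $2$ and $n$ points cover a set of measure at most $\theta$. Every element $g$ with a sufficiently long orbit has an $n$-long power. To see this, set $n_0=1$ and $n_{i+1}=n\cdot n_i!$. For some $i\le1/\theta$, the orbits with size in $(n_i,n_{i+1}]$ have total measure at most $\theta$, and $g^{n_i!}$ is then $n$-long. Long elements have the following property.
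\begin{itemize}
\item[(A)] If $g$ is $N'$-long and $B\subseteq\supp g$ has measure at least $\beta$, then $B$ contains $N$ distinct points $z,g^jz,\dots,g^{(N-1)j}z$, for some $1\le j\le N'$.
\end{itemize}
Indeed, the points of $B$ whose orbits have more than $N'$ points form a set of measure at least $\beta/2$. By averaging, this set has density at least $\beta/2$ in some orbit segment of length $N'$.

\medskip\noindent\emph{The elements $t$ and $w$.}
Choose a $2\kappa\ell$-long element $t$ with $\mu(\supp t)\le m+\epsilon$. Let $F=\Fix t$, and let $M$ be the clopen set of points whose $t$-orbit has more than $2\kappa\ell$ points. Then $\mu(M)\ge m-\epsilon-\theta\ge m/2$. By the usual marker construction, $M$ is a disjoint union of clopen Rokhlin towers for $t$ with heights in $[\kappa\ell,2\kappa\ell)$. Let $A$ be the union of the lowest $\ell$ levels of these towers. Then
\[
\frac m{4\kappa}\le\mu(A)\le\frac1\kappa .
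\]

By Lemma \ref{equidistribution}, any clopen set has at least a proportion $m/4$ of its measure in some translate of $M$. So there are translates $h_1M,\dots,h_qM$ that cover all of $X$ except a set of measure at most $m/4$. Apply Proposition \ref{fixing} to $\bigcup h_iA$. By Lemma \ref{toral}, the resulting subgroup contains an $N'$-long element $w$. Its support has measure at least $m-\epsilon\ge3m/4$, so it meets some $h_iM$ in measure at least $m/2q$. After replacing $w$ by $h_i^{-1}wh_i$, we have
\begin{equation}\label{w}
\mu(\supp w\cap M)\ge\epsilon,\qquad\mu(\supp w\cap A)\le\theta .
\end{equation}

For a clopen set $B$, put $\Delta_B(n)=\mu(B\setminus t^{-n}B)$. This is a subadditive function of $n$. Since every $t$-orbit in $M$ returns to $A$ regularly, a set that nearly avoids $A$ cannot be nearly invariant:
\begin{itemize}
\item[(B)] Suppose that $\mu(B\cap M)\ge\epsilon/2$, that $\mu(B\cap A)\le(L+2)\theta$, and that $1\le k\le L$. Then $\Delta_B(n)\ge\beta$ for some positive multiple $n\le\ell/4$ of $k$.
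\end{itemize}
To prove this, note that each $z\in M$ spends $\ell$ consecutive times from $[1,3\kappa\ell]$ in $A$. These times include a proportion $1/3\kappa$ of the multiples of $k$ in that range. For one such multiple $n'$ we therefore have $\mu(B\cap t^{-n'}A)\ge\epsilon/6\kappa$, and so $\Delta_B(n')\ge\epsilon/12\kappa$ by \eqref{constants}. Now write $n'$ as a sum of at most $12\kappa$ multiples of $k$, each at most $\ell/4$, and use subadditivity.

For $u\in G$, put $B(u)=uF\setminus F$ and $b(u)=\mu(B(u))$.
\begin{itemize}
\item[(C)] The commutator $[t^n,u]$ fixes $F\cap u^{-1}F$ pointwise. It fixes $x$ whenever $u$ fixes both $x$ and $t^nx$. Moreover, $b([t^n,u])=\Delta_{B(u)}(n)$.
\end{itemize}
The first two claims are immediate. For the third, let $x\in F$. Then $t^{-n}u^{-1}t^nux\in F$ if and only if $t^nux\in uF$. This always holds when $ux\in F$. When $ux\in B(u)$, it holds exactly if $t^nux\in B(u)$.

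\medskip\noindent\emph{Merging $F$ with $A$.}
We will find an element $f=[t^n,u]$ such that:
\begin{itemize}
\item[i)] $f$ has an orbit of at least $N$ points;
\item[ii)] $b(u)\le2\epsilon$;
\item[iii)] there is a set $E$ of at most $4(L+1)$ integers in $[0,\ell/2]$ such that $f$ fixes $x$ whenever $w$ fixes $t^ix$ for all $i\in E$.
\end{itemize}
By \eqref{w} and (B), there is an $n\le\ell/4$ for which the set $\{z\in\supp w: t^nz\in\Fix w\}$ has measure at least $\beta$. By (A), this set contains $N$ distinct points $z_i=w^{ij}z_0$. The map $[t^n,w^j]$ sends $z_i$ to $z_{i+1}$ for $i<N-1$.

\medskip\noindent Case I: $b(w^j)\le\epsilon$. Then $f=[t^n,w^j]$ has the required properties, with $E=\{0,n\}$.

\medskip\noindent Case II: $b(w^j)>\epsilon$. We use Khintchine's recurrence argument. If $\mu(B)=b>0$, the Cauchy--Schwarz inequality for the sum of the indicators of $t^{-i}B$, $0\le i<\lceil2/b\rceil$, gives a $k$ with $1\le k<2/b$ and $\mu(B\cap t^{-k}B)\ge b^2/2$. So by (C), if $b(v)>\epsilon$ there is a $k<2/\epsilon$ with
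\[
b([t^k,v])\le b(v)-b(v)^2/2 .
\]
Start with $v=w^j$ and repeatedly replace $v$ by $[t^k,v]$. Each step raises $1/b$ by at least $1/2$, so $b$ falls to $\epsilon$ or below within $2/\epsilon$ steps.

Let $v$ be the last element of this sequence with $b(v)>\epsilon$, let $k$ be the exponent used next, and put $B=B(v)$. Thus $\Delta_B(k)\le\epsilon$. By (C), $v$ fixes $x$ whenever $w$ fixes $x,tx,\dots,t^Lx$. A point of $A$ that is fixed by $v$ is not in $B$, so
\[
\mu(B\cap A)\le(L+1)\theta+L/\ell\le(L+2)\theta .
\]
Also $\mu(B\cap M)\ge\epsilon-\theta\ge\epsilon/2$. By (B), there is a least positive multiple $k'$ of $k$ with $\Delta_B(k')\ge\beta$, and $k'\le\ell/4$. Subadditivity gives $\Delta_B(k')\le\beta+\epsilon$. Hence $u=[t^{k'},v]$ satisfies
\[
\beta\le b(u)\le2\epsilon .
\]

By (A), the set $B(u)$ contains $N$ distinct points $y_i=t^{in}y_0$, for some $n\le N'$. The points $u^{-1}y_i$ lie in $F$, so $f=[t^n,u]$ sends $u^{-1}y_i$ to $u^{-1}y_{i+1}$ for $i<N-1$. This gives i) and ii), and iii) holds with $E=\{0,\dots,L\}+\{0,k'\}+\{0,n\}$.

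\medskip
In both cases $f$ fixes all of $F$ except a set of measure at most $2\epsilon$. By iii) and \eqref{w}, it also fixes the lowest $\ell/2$ levels of the towers, except for a set of measure at most $4(L+1)\theta$. By \eqref{constants},
\[
\mu(\supp f)\le(m+\epsilon)+2\epsilon-\frac m{8\kappa}+4(L+1)\theta<m-\epsilon .
\]
Together with i), this contradicts $m_N>m-\epsilon$.
\end{proof}

\subsection{The finite blocks of the action}

The group $G$ may move several points in lockstep, as happens when it acts on a finite cover of another interval. We now identify these blocks and divide them out.

\begin{lemma}\label{separation}
There is a sliding interval $J_*$ for $G$, with a point $a\in\Gamma$ in its interior, that has the following property. Suppose that $x,y\in J_*$ lie over distinct points of $\T$, or that $\{x,y\}=\{a^-,a^+\}$. Then some finitely generated subgroup of $G$ fixes one of $x,y$ and has the other in a toral component.
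\end{lemma}

\begin{proof}
Cover $X$ by finitely many translates of a sliding interval $J$. By Proposition \ref{fixing}, some finitely generated non-amenable subgroup $H$ has a fixed point in each translate. Let $W$ be the union of the components on which $H$ is non-amenable. After a conjugation, $W\cap J$ is a nonempty proper subset of $J$. So for some interior point $a$ of $J$, exactly one of $a^\pm$ lies in $W$. Let $M$ be the component of $H$ that contains it.

The pointwise stabilizer of $X\setminus W$ is normal in $H$ with amenable quotient, so its restriction to $M$ is non-amenable. By Lemma \ref{toral}, it has a finitely generated subgroup $K$ with a toral component inside $M$. After conjugating $K$ in $H$, this component contains an interval on one side of $a$, while $K$ fixes an interval on the other side.

Let $J_*\subseteq J$ be an interval around $a$ that is shorter than both of these intervals. Given $x<y$ in $J_*$ over distinct points of $\T$, choose $g\in G$ that translates $J_*$ so that $a$ lies between $gx$ and $gy$. Then $g^{-1}Kg$ has the required property.
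\end{proof}

Fix $k$ such that $k$ translates of $J_*$ cover $X$.

\begin{lemma}\label{small group}
Each $x\in X$ lies in a toral component of a finitely generated subgroup whose support has arbitrarily small measure.
\end{lemma}

\begin{proof}
By Proposition \ref{small}, there is an element $f$ of arbitrarily small support with an orbit of more than $2k$ points. Three points of this orbit lie in one translate of $J_*$. So after replacing $f$ by a conjugate of a power, Lemma \ref{separation} gives a subgroup $K$ such that $f$ maps a point of a toral component of $K$ into $\Fix K$. Hence $K$ has a sliding interval $I$ with $fI\subseteq\Fix K$.

Let $h_1,\dots,h_4\in K$ translate $I$ as in $(\ast)$. The elements $h_if^{-1}h_i^{-1}f$ agree with the $h_i$ on $I$, so they generate a group with a toral component. Its support has measure at most $5\mu(\supp f)$. By minimality, a conjugate of this group has $x$ in a toral component.
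\end{proof}

Let $[x]$ be the set of points $y$ such that \emph{no} finitely generated subgroup both fixes $y$ and has $x$ in a toral component.

\begin{lemma}\label{blocks}
The sets $[x]$ are the classes of a closed $G$-invariant equivalence relation, and each has at most $2k$ points. Moreover:
\begin{itemize}
\item[(a)] $y\in[x]$ if and only if $y$ has a finite orbit under every finitely generated subgroup that fixes $x$.
\item[(b)] If $U$ is a clopen set containing $[x]$, then some finitely generated subgroup fixes $x$ and has toral components that cover $X\setminus U$.
\item[(c)] If $Q$ is a finite set disjoint from $[x]$, then some finitely generated subgroup fixes $Q$ pointwise and has $x$ in a toral component.
\end{itemize}
\end{lemma}

\begin{proof}
The relation is $G$-invariant, and it is closed because components and fixed sets are open. By Lemma \ref{small group}, $\mu([x])=0$. The closed set $[x]$ is invariant under the stabilizer of $x$, and the closure of an infinite orbit of a finitely generated group has positive measure. So if $y\in[x]$, then $y$ satisfies the finite orbit condition in (a). That condition implies $x\in[y]$ by definition. Exchanging $x$ and $y$ proves both symmetry and (a).

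Transitivity follows from (a) by passing to a subgroup of finite index. By Lemma \ref{separation}, a class meets $J_*$ only in points over a single point of $\T$. Hence it has at most $2k$ points.

For (b), each $z\notin U$ lies in a toral component of a finitely generated subgroup that fixes $x$. Take a finite subcover, and the group generated by the corresponding subgroups.

For (c), choose $U$ disjoint from $Q$, and let $H$ be given by (b). Let $K$ have $x$ in a toral component and have very small support. By Lemma \ref{equidistribution}, some $h\in H$ satisfies $hQ\cap\supp K=\emptyset$. Then $h^{-1}Kh$ is the required group.
\end{proof}

Let $\pi\colon X\to Y$ be the quotient by this relation, let $R$ be the kernel of the action of $G$ on $Y$, and put $\Gb=G/R$. The orbits of $R$ have at most $2k$ points, so $R$ is locally finite and has finite exponent.

The space $Y$ is compact and Hausdorff, and $\Gb$ acts on it minimally. The image of a nonempty clopen subset of $X$ has nonempty interior, because finitely many of its translates cover $Y$. If $M$ is a component of a finitely generated subgroup $H$, then $\pi(M)$ is clopen. Indeed, by (a) the union of all components of $H$ is a union of classes, and their images are $H$-minimal sets, hence equal or disjoint. It follows that $Y$ is totally disconnected.

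Neumann's lemma {\bf\cite{Neumann}} states that a finite set of points with infinite orbits can be moved off any given finite set. Together with (c), it gives the following.
\begin{itemize}
\item[$(\ast\ast)$] If $x\in Y$ and $P_1\subseteq Y\setminus\{x\}$ is finite, then some element of $\Gb$ is the identity near $x$ and moves $P_1$ off any prescribed finite set.
\end{itemize}

\subsection{Supports near a finite set}

For $U\subseteq Y$, let $\Gb_U$ be the group of elements of $\Gb$ that are supported in $U$. Say that $\Gb$ \emph{concentrates} at a set $P\subseteq Y$ if $\Gb_U$ is nontrivial for every neighborhood $U$ of $P$.

\begin{proposition}\label{finite}
The group $\Gb$ concentrates at a finite set.
\end{proposition}

\begin{proof}
For an integer $r\ge1$, put $\Phi_r(v)=|\Br(v)|+r\mu(\supp v)$. Let $\phi_r\ge1$ be the infimum of $\Phi_r$ on $G\setminus R$, and choose $v_r\notin R$ with $\Phi_r(v_r)\le2\phi_r$. An element with an orbit of more than $2k$ points is not in $R$. So Proposition \ref{small} gives $\phi_r/r\to0$, and hence $\mu(\supp v_r)\to0$.

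Along a subsequence, the closures of the sets $\{x\in X: v_rx\notin[x]\}$ converge in the Hausdorff topology to a set $Z$. Then $\Gb$ concentrates at $\pi(Z)$, and it suffices to show that $Z$ is finite. If $\phi_r$ is bounded, then $\supp v_r$ consists of boundedly many intervals whose lengths tend to $0$, and we are done.

Otherwise $\phi_r\to\infty$. Pass to a further subsequence along which the measures
\[
\nu_r=\frac1{\phi_r}\Big(\sum_{x\in\Br(v_r^{-1})}\delta_x\ +\ r\,\mu|_{\supp v_r}\Big)
\]
converge weakly to a measure $\nu$. Its mass is at most $2$. We claim that
\begin{equation}\label{heavy}
\nu(\supp K)\ge1/4\quad\text{if $K$ is finitely generated and has a component meeting }Z .
\end{equation}

Let $M$ be such a component, put $V=\supp K$, and let $v=v_r$ with $r$ large. The closed set $\{x\in M:vx\in[x]\}$ is nonempty, because $v$ has small support. It is not all of $M$, because $M$ meets $Z$. So it is not $K$-invariant, and $[v,h]\notin R$ for some $h$ in a fixed finite generating set of $K$.

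Of the two points over a discontinuity of $v^{-1}h^{-1}v$, at least one, say $x$, is in the support of this map. Then $vx$ and $h^{-1}vx$ lie in $V$. One of the three factors is discontinuous where it is applied, so $vx\in\Br(v^{-1})$, or $vx\in\Br(h^{-1})$, or $h^{-1}vx\in\Br(v^{-1})$. Therefore
\[
|\Br([v,h])|\le4\,|\Br(v^{-1})\cap V|+3\,|\Br(h)| .
\]
By \eqref{support}, also $\mu(\supp[v,h])\le3\mu(\supp v\cap V)$. Hence
\[
\phi_r\le\Phi_r([v,h])\le4\phi_r\,\nu_r(V)+3\,|\Br(h)| .
\]
Since $V$ is clopen, dividing by $\phi_r$ and passing to the limit proves \eqref{heavy}.

Now let $x\in Z$, let $U$ be a clopen set containing $[x]$, and take $H$ as in Lemma \ref{blocks}(b). Let $K$ have $x$ in a component, with $\mu(\supp K)\le\eta$. For every $h\in H$, \eqref{heavy} applies to $h^{-1}Kh$ and gives $\nu(h^{-1}\supp K)\ge1/4$. Average this over the random walk on $H$. By Lemma \ref{equidistribution},
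\[
1/4\le\nu(U)+C\eta ,
\]
where $C$ depends only on $H$. By Lemma \ref{small group}, $\eta$ can be arbitrarily small, so $\nu(U)\ge1/4$. Shrinking $U$ gives $\nu([x])\ge1/4$. Thus $Z$ meets at most eight classes.
\end{proof}

Given a finite set $P\subseteq Y$ and $x\in P$, put $P_1=P\setminus\{x\}$. A \emph{split neighborhood} of $(P,x)$ is a disjoint union $U=U_0\sqcup U_1$ of clopen neighborhoods $U_0$ of $x$ and $U_1$ of $P_1$.

\begin{proposition}\label{mixing}
There is a pair $(P,x)$ such that, for every split neighborhood $U$, some element of $\Gb_U$ maps a point of $U_0$ into $U_1$.
\end{proposition}

\begin{proof}
Suppose not. Then for every pair $(P,x)$ and every sufficiently small split neighborhood, $\Gb_U$ preserves $U_0$ and $U_1$. Let $P$ be a set of least cardinality at which $\Gb$ concentrates.

\medskip\noindent Case I: $|P|\ge2$. Fix $x\in P$. By $(\ast\ast)$, choose $\varphi$ that is trivial near $x$ and has $\varphi P_1\cap P=\emptyset$. By Lemma \ref{blocks}(c), choose a subgroup $H$ that fixes $P_1$ and acts minimally on a clopen neighborhood $O$ of $x$. Take $U$ so small that $\Gb_U$ preserves both parts, $U_0\subseteq O\cap\Fix\varphi$, and $\varphi U_1\cap U=\emptyset$. By the minimality of $P$, we may also assume that $\Gb_{U_0}$ and $\Gb_{U_1}$ are trivial.

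Let $v,v'\in\Gb_U$. The element $v\varphi v^{-1}\varphi^{-1}$ is trivial on $U_0$ and agrees with $v$ on $U_1$. Its commutator with $v'$ is supported in $U_1$, so it is trivial. Hence $[v,v']$ is supported in $U_0$, and it is trivial as well. Thus $\Gb_U$ is abelian.

On the other hand, a nontrivial $v\in\Gb_U$ moves some point of $U_0$. So it moves a point $hx\in U_0$ with $h\in H$. Let $V\subseteq U_0$ be a neighborhood of $hx$ with $vV\cap V=\emptyset$. The group $\Gb$ concentrates at $hP=P_1\cup\{hx\}$, so there is a nontrivial $v'\in\Gb_{V\cup U_1}$. It moves a point of $V$ and no point of $vV$. So it does not commute with $v$, a contradiction.

\medskip\noindent Case II: $|P|=1$. The points at which $\Gb$ concentrates form a closed invariant set, which must be all of $Y$. Choose $z\in J_*$ with $\pi(z)$ in the interior of $\pi(J_*)$. For $\eta>0$, let $J_\eta$ be the set of points of $J_*$ within distance $\eta$ of $z$. Since $[z]$ meets $J_*$ over a single point of $\T$, the set $\pi(J_\eta)$ is a neighborhood of $\pi(z)$. Let $v$ be a nontrivial element supported in it.

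The support of $v$ is open, so $v\pi(y)=\pi(y')$ for some $y,y'\in J_\eta$ over distinct points of $\T$. Let $g\in G$ translate $J_*$ so that the point $a$ of Lemma \ref{separation} lies between $gy$ and $gy'$. Then $gvg^{-1}$ is supported in the image of the $2\eta$-neighborhood of $a$, and it moves a point from one side of $a$ to the other. Now $\pi(a^-)\ne\pi(a^+)$ by Lemma \ref{separation}, and $\eta$ is arbitrary. This contradicts our assumption for the set $\{\pi(a^-),\pi(a^+)\}$.
\end{proof}

\subsection{Construction of 3--cycles}

\begin{proposition}\label{alternating}
Every nontrivial normal subgroup of $\Gb$ contains a copy of $\A(\Lambda)$ for some $\Lambda\cong\Z^4$.
\end{proposition}

\begin{proof}
\emph{A first 3--cycle.} Let $(P,x)$ be as in Proposition \ref{mixing}. By $(\ast\ast)$, choose $\varphi$ and $\psi$, both trivial near $x$, such that the sets $P$, $\varphi P_1$ and $\psi(P_1\cup\varphi P_1)$ are disjoint. By Lemma \ref{blocks}(c), there is a finitely generated $H\le G$ that fixes $\pi^{-1}(P_1\cup\psi P_1)$ pointwise and has a point over $x$ in a toral component.

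Let $J$ be a sliding interval in this component, with group $\Lambda$. Take $J$ so short that some element of $G$ translates it into $J_*$. Then $\pi$ identifies no two points of $J$ that lie over distinct points of $\T$. Let $J'$ be an interval of length at most $|J|/100$ at the center of $J$. Choose $h\in H$ such that $hx$ is in the interior of $\pi(J')$.

Now take a split neighborhood $U$ so small that:
\begin{itemize}
\item[i)] $\varphi$ and $\psi$ are trivial on $U_0$, and $hU_0\subseteq\pi(J')$;
\item[ii)] the sets $U$, $\varphi U_1$ and $\psi(U_1\cup\varphi U_1)$ are disjoint;
\item[iii)] $H$ is trivial on $U_1\cup\psi U_1$.
\end{itemize}
Choose $v\in\Gb_U$ for which the clopen set $I_0=U_0\cap v^{-1}U_1$ is nonempty, and put $f=\varphi v^{-1}\varphi^{-1}v$. The map $f$ is supported in $U\cup\varphi U_1$. It fixes $U_0\setminus I_0$ and maps $I_0$ into $U_1$. So the supports of $f$ and $\psi f\psi^{-1}$ meet exactly in $I_0$, and \eqref{cycle} gives a 3--cycle on $I_0$, $fI_0$ and $\psi fI_0$.

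Conjugating this 3--cycle by $h$, we obtain $c\in\Gb$ of order three, supported on three disjoint clopen sets $I$, $cI$ and $c^2I$. Here $I\subseteq\pi(J')$, and $H$ is trivial on $cI\cup c^2I$.

\medskip\noindent\emph{Translating and restricting $c$.}
We identify a clopen subset of $Y$ contained in $\pi(J)$ with its preimage in $J$. So $I$ is a finite union of intervals in $J'$, and $H$ carries it to its translates by $\Lambda$ in the middle half of $J$. For a clopen set $B\subseteq I$, let $c_B$ be the map that equals $c$ on $B\cup cB\cup c^2B$ and is the identity elsewhere. Call $B$ \emph{good} if $c_B\in\Gb$.

Let $B$ be good. The conjugates of $c_B$ by $H$ include the 3--cycles on $B+\lambda$, $cB$, $c^2B$. The cycles $(1\,4\,5)$, $(2\,4\,5)$, $(3\,4\,5)$ generate $\mathrm{Alt}(5)$, so we have:
\begin{itemize}
\item[$(\dagger)$] $\Gb$ contains the 3--cycle on any three disjoint $\Lambda$-translates of $B$ in the middle half of $J$.
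\end{itemize}

Next suppose that $B'=B\cap(I+\lambda)$ is nonempty, where $\lambda\in\Lambda$. Choose $\lambda'\in\Lambda$ close to $|J|/20$. By $(\dagger)$ applied to $I$, the group $\Gb$ contains the 3--cycle on $I+\lambda$, $I+\lambda+\lambda'$, $I+\lambda+2\lambda'$. Its support meets that of $c_B$ in $B'$. So by \eqref{cycle}, $\Gb$ contains the 3--cycle on $B'$, $cB'$, $B'+\lambda'$. This cycle and its conjugate by $c_B$ generate the alternating group on the four sets $B'$, $cB'$, $c^2B'$, $B'+\lambda'$. Hence $B'$ is good, and so is $B\setminus B'$.

Let $b$ be the leftmost endpoint of $I$. Intersecting $I$ with a translate whose rightmost endpoint is just to the right of $b$ gives a good interval $[b,b+\delta)$. For $\lambda\in\Lambda\cap(0,\delta)$, removing $I+\lambda$ from this interval shows that $[b,b+\lambda)$ is good.

Fix $\lambda_0\in\Lambda\cap(0,\delta)$. By $(\dagger)$, $\Gb$ contains every 3--cycle of subintervals of $[b,b+\lambda_0)$ with endpoints in $b+\Lambda$. These generate a copy of $\A(\lambda_0^{-1}\Lambda)$, whose support shrinks to the point $\pi(b^+)$ as $\lambda_0\to0$.

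\medskip\noindent\emph{Normal subgroups.}
Let $g$ be a nontrivial element of a normal subgroup $N$, and let $V$ be a nonempty open set with $gV\cap V=\emptyset$. By minimality, a conjugate $K$ of one of the groups just constructed is supported in $V$. For $u,u'\in K$ we have the classical double commutator identity $[u^{-1},u']=[[u,g],u']$, and the right side lies in $N$. Since $K$ is perfect, $K\le N$.
\end{proof}

\subsection{Completion of the proof}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $G$ is finitely generated. Let $X_1,\dots,X_n$ be the components on which the restriction $G_i$ of $G$ is non-amenable. After the intervals of $X_i$ are concatenated and rescaled, the preceding results apply to $G_i$. Let $R_i\le G_i$ be the corresponding locally finite normal subgroup of finite exponent.

For $W\subseteq\{1,\dots,n\}$, let $N_W$ be the normal subgroup of $G$ consisting of the elements supported in $\bigcup_{i\in W}X_i$. Regard it as a subgroup of $\prod G_i$. For $W=\{1,\dots,n\}$ the quotient $G/N_W$ is amenable, so $N_W$ is non-amenable and is not contained in $\prod R_i$.

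Choose $W$ minimal with $N_W\not\le\prod R_i$. For some $i\in W$, the image of $N_W$ in $G_i/R_i$ is a nontrivial normal subgroup. By Proposition \ref{alternating}, this image contains a copy of $\A(\Lambda)$ with $\Lambda\cong\Z^4$. Let $H$ be its preimage in $N_W$, and let $K$ be the kernel of $H\to\A(\Lambda)$.

Restriction to $X_i$ maps $K$ into $R_i$. The kernel of this restriction lies in $N_{W\setminus\{i\}}$, which is contained in $\prod R_j$ by the minimality of $W$. So $K$ is locally finite and has finite exponent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Let $G$ be non-amenable, let $H$ be given by Theorem \ref{main}, and let $e$ be the exponent of the kernel $K$ of $H\to\A(\Lambda)$. By Remark \ref{remark A}, every finite group is a subquotient of $H$, and $H$ has nontrivial elements of both finite and infinite order. No law holds in all finite groups, so this proves iii) and iv).

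Since $\A(\Lambda)$ has no nontrivial finite quotient, every finite quotient of $H$ is a quotient of $K$. If $G$ were residually finite, then $H$ would have exponent dividing $e$, which it does not. This proves i). Finally, finitely presented subgroups of $\E$ are residually finite by Theorem 7.1 of {\bf\cite{DFG1}}, so ii) follows from i).
\end{proof}

\end{document}
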